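\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{booktabs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ram}{\mathfrak{c}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\title{Amicable numbers and a divisor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11A25; Secondary 11N37, 11L07}
\keywords{Amicable numbers, sum-of-divisors function, additive divisor problem}

\begin{document}
\begin{abstract}
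Let $A(x)$ be the number of integers up to $x$ that belong to an amicable
pair, and put $L(x):=\exp(\log x\,\log_3x/\log_2x)$, where $\log_k$ is the
$k$-fold logarithm. A recent paper of Pollack shows that
$A(x)\le x/L(x)^{1/2+o(1)}$ and suggests that the true exponent is $2$.
We prove that $A(x)\le x/L(x)^{c}$ for all large $x$, with an absolute
constant $c>13/8$.
\end{abstract}
\maketitle

\section{Introduction}

Write $\sigma(n)$ for the sum of the divisors of $n$, and put
$s(n):=\sigma(n)-n$. Two different positive integers $n,n'$ make up an
\textsf{amicable pair} when $s$ interchanges them, that is, when
\[ \sigma(n)=\sigma(n')=n+n'. \]
The example $220,284$ dates from antiquity, yet it remains open whether there
are infinitely many. What can be proved is that they are scarce. Let $A(x)$
count the members of amicable pairs in $[1,x]$, and set
\[ L(x):=\exp\left(\log x\,\frac{\log_3x}{\log_2x}\right), \]
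where $\log_k$ is the $k$-fold logarithm. Table~\ref{tab} lists some
milestones; a fuller history is in \cite{Pollack2026}.

\begin{table}[!ht]
\centering
\caption{Some earlier upper bounds for $A(x)$. The constants $c$ are positive.}
\label{tab}
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular*}{\textwidth}{@{\extracolsep{\fill}}llll@{}}
\toprule
Bound & Author & Year & Reference\\
\midrule
$o(x)$ & Erd\H{o}s & 1955 & \cite{Erdos}\\
$O(x\exp\{-c(\log x\,\log_2x)^{1/3}\})$ & Pomerance & 1981 & \cite{Pomerance1981}\\
$x\exp\{-(\frac12+o(1))\sqrt{\log x\,\log_3x}\}$ & Pomerance & 2015 & \cite{Pomerance2015}\\
$x/L(x)^{1/2+o(1)}$ & Pollack (proof by ChatGPT Astra) & 2026 & \cite{Pollack2026}\\
\bottomrule
\end{tabular*}
\end{table}

We sharpen the last entry as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>13/8$ such that, for all large $x$,
\[ A(x)\le x/L(x)^{c}. \]
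\end{theorem}

A heuristic in \cite{Pollack2026} predicts that $A(x)=x/L(x)^{2+o(1)}$.
Theorem~\ref{thm:main} covers a little over three quarters of the way from
$1/2$ to $2$. We have not been able to reach $2$. The margin $c-13/8$ is
effective but very small, and we have not computed it.

The number $13/8$ marks a known barrier. We shall see that, with few
exceptions, both members of a pair lie in a highly factorable set of density
at most about $1/L(x)$. To count solutions of $n+n'=M$ in such a set, one
studies $n$ in the class $M$ modulo large divisors of $n'$. Moduli up to
$x^\vartheta$ lead to the exponent $1+\vartheta$. The same principle governs
upper bounds for consecutive smooth numbers, where de la Bret\`eche and
Drappeau \cite{BD} obtained $\vartheta=3/5$ and Pascadi \cite{Pascadi}
obtained $\vartheta=5/8$. The spectral methods behind these results stop at
$5/8$ even under Selberg's eigenvalue conjecture, and Pascadi remarks that
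factorable moduli do not appear to help. Those theorems also concern a fixed
residue, whereas our $M$ is of size $x$. (Large residues are treated by
Lichtman \cite{Lichtman} at some cost in the exponent, and a remark in
\cite{Pascadi} anticipates $5/8$ for large factorable residues.)

As in the dispersion method \cite{BFI,Drappeau}, we remove unknown
coefficients by Cauchy--Schwarz. What is left is a quadratic divisor problem
in the sense of \cite{DFI}: a correlation of the divisors of $b_1t+m_1$ and
$b_2t+m_2$ over $t\le T$. The exponent $5/8$ corresponds to
$b_1,b_2\approx\sqrt T$, where the spectral error term, of size
$\sqrt{b_1b_2T}$ (see for instance \cite{GM}), catches up with the main term.
Our main new tool, Proposition~\ref{prop:divisor}, goes slightly past this
point when $b_1,b_2$ are smooth. Its proof uses no automorphic forms. It
combines Jutila's circle method \cite{Jutila}, taken with factorable moduli
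as in Munshi \cite{Munshi}, the $q$-analogue of van der Corput's method
\cite{HB,GR}, and a comparison with random matrices.

\subsection*{Definitions and notation}
The letter $p$ is reserved for primes, $\tau$ is the divisor function, and
$\E$ denotes an average. An integer is \textsf{$y$-smooth} if it has no prime
factor above $y$. A divisor $d$ of $n$ is \textsf{unitary} if $(d,n/d)=1$.
We put $\e(z):=e^{2\pi iz}$, and $\bar a$ in $\e(\bar a/c)$ is the inverse of
$a$ modulo $c$. The Ramanujan sums
$\ram_r(w):=\sum_{u\bmod r,\,(u,r)=1}\e(uw/r)$ are multiplicative in $r$ and
satisfy
\begin{equation}\label{eq:ram}
\one_{d\mid w}=\frac1d\sum_{r\mid d}\ram_r(w),\qquad
\ram_r(w)=\sum_{d\mid(r,w)}d\,\mu(r/d),\qquad |\ram_r(w)|\le(r,w).
\end{equation}
We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm
of a matrix.

\subsection*{Statement of AI usage}
The arguments and text of this paper were produced by an AI system. They have
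not been formally verified.

\section{Proof of Theorem \ref{thm:main}}

Throughout this section $x$ is large, $X:=x\log x$, $y:=\log x$ and
$L:=L(x)$. We begin with two lemmas. The first is a case of
\cite[Theorem 1.1]{Pollack2011}.

\begin{lemma}\label{lem:gcd}
There is a constant $\rho>0$ such that, for large $X$ and
$G>\exp(\sqrt{\log_2X})$, at most $X/G^\rho$ integers $n\le X$ have
$(n,\sigma(n))>G$.
\end{lemma}

Let $H$ be the completely multiplicative function with $H(p):=\min\{p,y\}$.
Put $\eta:=(\log_3x-2\log_4x)/\log_2x$, so that $x^\eta=L^{1+o(1)}$. Both
$H$ and the argument for (a) below come from \cite[Lemma 2]{Pollack2026}.

\begin{lemma}\label{lem:H}
\textup{(a)} We have $\sum_{b\le X}H(\sigma(b))^\eta/b\le L^{o(1)}$.

\textup{(b)} For $v\le X$, at most $H(v)x^{o(1)}$ squarefree $V$ satisfy
$\sigma(V)=v$.

\textup{(c)} For fixed $\varepsilon>0$, at most $x^{\varepsilon+o(1)}$
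integers $v\le X$ satisfy $v/H(v)\le x^\varepsilon$.
\end{lemma}

\begin{proof}
(a) Let $\vartheta:=1+1/\log_2x$. As $X^{\vartheta-1}=L^{o(1)}$, an Euler
product bounds the sum by $L^{o(1)}\exp(\sum_pH(p+1)^\eta p^{-\vartheta})$;
higher prime powers contribute a bounded factor. Since
$H(p)^\eta\le\min\{p^\eta,y^\eta\}$ and $y^\eta=\log_2x/(\log_3x)^2$,
\[
\sum_p\frac{H(p+1)^\eta}{p^\vartheta}\ll\sum_{v\ge1}\frac{H(v)^\eta}{v^\vartheta}
\ll\exp\Big(y^\eta\sum_pp^{-\vartheta}\Big)=(\log x)^{o(1)}.
\]
(b) Each $V$ gives a different set of divisors $p+1$ of $v$ with product $v$.
So the count is at most $H(v)\prod_{d\mid v}(1+1/H(d))$. As $v$ has $O(y)$
prime factors, $\sum_{d\mid v}1/H(d)\ll\prod_{p\le y}(1-1/p)^{-1}\ll\log y$.

(c) For any fixed $\theta\in(0,1)$, the count is at most
$x^\varepsilon X^\theta\sum_vH(v)v^{-1-\theta}$. By its Euler product, the
last sum is $\exp(O_\theta(y^{1-\theta}))=x^{o(1)}$.
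\end{proof}

Our first proposition says that $n+n'$ is nearly $y$-smooth, so that it takes
very few values.

\begin{proposition}\label{prop:structure}
Fix $\varepsilon>0$. With at most $xL^{-2+o(1)}$ exceptions, an amicable pair
$\{n,n'\}$ having a member in $[1,x]$ has the following properties. The sum
$M:=n+n'$ satisfies $M\le X$ and $M/H(M)\le x^\varepsilon$. The numbers
$n,n'$ have squarefree, $x^\varepsilon$-smooth unitary divisors $a,a'$ which
are coprime to $M$ and of size $x/L^{O(1)}$.
\end{proposition}

Steps 1 and 2 below follow \cite[Proposition 3 and Case I]{Pollack2026},
which draws on \cite{Pomerance2015}. We repeat them because we need a smaller
exceptional set.

\begin{proof}
\textbf{Step 1: Preparation.}
We have $M=\sigma(n)=\sigma(n')\le X$ and $(n,n')=(n,\sigma(n))$. There are
$O(\sqrt t)$ squarefull numbers up to $t$. By this and Lemma~\ref{lem:gcd},
we may assume that $(n,n')\le L^{2/\rho}$, and that $n,n'$ exceed $x/L^2$ and
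have squarefull parts at most $L^4$. Let $a$ be the product of the primes
$p\parallel n$ with $p\nmid n'$, and define $a'$ symmetrically. Then $n=Ba$
and $n'=B'a'$ with $B,B'\le L^{O(1)}$ and $(aa',M)=1$. Every further
exceptional set will save a power of $x$.

Suppose that $R\mid a$, $V\mid a'$ and $n=mR$. Then $(R,\sigma(R))=1$ and
$(\sigma(m),V)=1$, because $\sigma(m)\sigma(R)=M$. Also
$\sigma(m)\sigma(R)\equiv mR\pmod V$. Hence, if two values $R\ne R'$ occur
with the same $m$ and $V$, then
\begin{equation}\label{eq:twoR}
V\mid\sigma(R)R'-\sigma(R')R\ne0.
\end{equation}

\step{Step 2: Large primes.}
Fix a large integer $k$ and put $\theta:=k^{-4}$. Let $p$ be the largest
prime dividing $aa'$. By symmetry we may take $p\mid a'$.

Suppose that $p>x^{4/5}$, and write $n'=m'p$, so that $m'\le x^{1/5+o(1)}$.
From $n=s(m')p+\sigma(m')$ and $\sigma(n)=\sigma(m')(p+1)$ we get
\begin{equation}\label{eq:linear}
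s(m')\sigma(n)=\sigma(m')(n-m').
\end{equation}
If $a$ has a prime factor $p_1>x^{0.22}$, write $n=mp_1$. Then
\eqref{eq:linear} reads
$p_1(\sigma(m')m-s(m')\sigma(m))=s(m')\sigma(m)+\sigma(m')m'>0$. So $m,m'$
determine $n$, and there are at most $x^{0.98+o(1)}$ such pairs. Otherwise
$a$ has a divisor $D\in(x^{1/2},x^{0.72}]$. We have $D\mid n$,
$\sigma(D)\mid\sigma(m')(n-m')$ and $(D,\sigma(D))=1$. Given $m'$ and $D$,
this puts $n$ in one class to a modulus at least $D^2/\sigma(m')$. These
pairs number at most $\sum_{m',D}(1+X\sigma(m')/D^2)\le x^{0.92+o(1)}$.

Suppose next that $x^\theta<p\le x^{4/5}$. Since $p+1\mid\sigma(B)\sigma(a)$,
we can write $p+1=g\prod_{p'\mid a}e_{p'}$ with $g\mid\sigma(B)$ and
$e_{p'}\mid p'+1$. The primes $p'\mid a$ with $e_{p'}\le p'^{9/10}$ have
product at least $a/(p+1)^{10/9}>x^{1/10}$. From them we can form a divisor
$R>x^{\theta/10}$ of $a$ which is either a prime or at most $x^{\theta/5}$.
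Write $n=mR$. Then $p+1$ is a divisor of $\sigma(m)$ times an integer at most
$(X/m)^{9/10}$. Given $m$ and $p$, there is at most one $R$ of each of the
two kinds, since otherwise \eqref{eq:twoR} with $V=p$ gives a nonzero
multiple of $p$ of absolute value less than $p$. So these pairs number at
most
\[ x^{o(1)}\sum_{m\le Xx^{-\theta/10}}(X/m)^{9/10}\le x^{1-\theta/100+o(1)}. \]
From now on $aa'$ is $x^\theta$-smooth.

\step{Step 3: The size of $H(M)$.}
Put $l:=k-6$, so that $6/k^2<1/l-1/k<7/k^2$. We can factor $a=R_1\cdots R_k$
and $a'=V_1\cdots V_l$, with each $R_i$ within a factor $x^{2\theta}$ of
$x^{1/k}$ and each $V_j$ within a factor $x^{2\theta}$ of $x^{1/l}$. Fix $j$
and write $V:=V_j$.

Let $\mathcal R$ be the set of $R\le x^{1/k+2\theta}$ with $(R,\sigma(R))=1$.
Call $R\in\mathcal R$ \textsf{ambiguous} for $V$ if \eqref{eq:twoR} holds for
some $R'\in\mathcal R$, and let $b(V)$ count such $R$. The divisor bound
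gives $\sum_Vb(V)\le x^{2/k+4\theta+o(1)}$. So at most
$x^{1/k+5/k^2+4\theta+o(1)}$ values of $V$ have $b(V)>x^{1/k-5/k^2}$. Counting
their multiples $n'$, we see that they account for at most
$x^{1-1/k^2+6\theta+o(1)}$ pairs, which we discard.

We also discard the pairs for which at least $k/2$ of the $R_i$ are ambiguous
for $V$. Choosing $V$, then $B$, then the $R_i$, we find that they number at
most
\[ x^{1/l+2\theta}\cdot x^{1+2k\theta-5/(2k)+o(1)}\le x^{1-1/k}. \]

For the remaining pairs, write $\sigma(V)=ge_1\cdots e_k$ with
$g\mid\sigma(B)$ and $e_i\mid\sigma(R_i)$. Some unambiguous $R_i$ has
$e_i\le\sigma(V)^{2/k}\le x^{3/k^2}$. With $m:=n/R_i$ we have
$\sigma(V)/e_i\mid\sigma(m)$. We count the pairs with
$\sigma(V)/H(\sigma(V))>x^{11/k^2}$ by choosing in turn $m$, $\sigma(V)/e_i$,
$e_i$ and $V$, using Lemma~\ref{lem:H}(b) for the last choice. The
unambiguous $R_i$ is then determined. So the count is at most
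\[
x^{1-1/k+2\theta}\cdot x^{3/k^2}\cdot x^{1/l+2\theta-11/k^2+o(1)}
\le x^{1-1/k^2+4\theta+o(1)}.
\]
After these pairs are discarded for every $j$, complete multiplicativity
gives $M/H(M)\le\sigma(B')x^{11/k}\le x^{12/k}$. It remains to take $k$ large.
\end{proof}

We now state the divisor estimate, postponing its proof to
\S\ref{sec:divisor}.

\begin{proposition}\label{prop:divisor}
There is an absolute constant $\kappa>0$ such that the following holds for
large $T$, with $K:=T^\kappa$. For $\nu=1,2$, let
$\Lambda_\nu(t):=b_\nu t+m_\nu$ have integer coefficients, with
$m_1b_2\ne m_2b_1$ and $(b_1,b_2)\le K$, and suppose that
\[ 1\le b_\nu\le K\sqrt T,\qquad|m_\nu|\le Kb_\nu T,\qquad
0<S_\nu\le K\sqrt{b_\nu T}. \]
Assume that $b_\nu=b_\nu'b_\nu''$, where $b_\nu''\le K$ and $b_\nu'$ is
squarefree, $K$-smooth and coprime to $m_\nu b_\nu''$. Let
$\Delta\mid(b_1'',b_2'')$, and let $\mathcal S_\nu$ consist of the integers
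coprime to $b_\nu$ in a given class modulo $\Delta$. Let $W$ be a $C^\infty$
function supported in $[1,2]^2\times[-1,1]$ whose derivatives of each order
$j\ge0$ are $O_j(K^j)$. Then
\[
\sum_{s_1\in\mathcal S_1}\sum_{s_2\in\mathcal S_2}\Bigg(
\sum_{\substack{t\in\Z\\s_1\mid\Lambda_1(t),\ s_2\mid\Lambda_2(t)}}
W\Big(\frac{s_1}{S_1},\frac{s_2}{S_2},\frac tT\Big)
-\varrho(s_1,s_2)\int W\Big(\frac{s_1}{S_1},\frac{s_2}{S_2},\frac tT\Big)\,dt
\Bigg)\ll\frac TK,
\]
where $\varrho(s_1,s_2)$ is the density of the integers $t$ satisfying both
divisibility conditions.
\end{proposition}

We need two estimates for bilinear sums. Fix a small $\varepsilon>0$ and put
\[ F:=x^\varepsilon,\qquad N:=x^{1/2}F,\qquad Q:=x^{1/2}F^{-11},\qquad
Z:=F^{C_0}, \]
where $C_0\ge6$ is an absolute constant chosen in Proposition~\ref{prop:box}.
Let $1\le M\le X$ be an integer, and let $\alpha_u,\beta_v$ be supported on
$1\le u,v\le N$ and bounded by $1$. The first estimate is of
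Bombieri--Vinogradov type.

\begin{lemma}\label{lem:BV}
If $\lambda_r\ll x^{o(1)}$ is supported on squarefree $r\in(Z,Q]$ coprime to
$M$, then
\[ \sum_{u,v}\alpha_u\beta_v\sum_r\frac{\lambda_r}r\ram_r(M-uv)
\ll x^{1+o(1)}/F. \]
\end{lemma}

\begin{proof}
For such $r$, checking one prime at a time gives
\[
\frac{\ram_r(M-uv)}r=\frac1{\phi(r)}\sum_{r_1r_2r_3=r}
\frac{\mu(r_3)}{r_2}\one_{r_3\mid uv}
\sum_{\substack{\chi\bmod r_1\\ \text{primitive}}}\chi(uv)\overline{\chi(M)}.
\]
Fix $r_2$, $r_3$ and $g:=(u,r_3)$, so that $r_3\mid uv$ becomes $r_3/g\mid v$.
The large sieve \cite[Theorem 7.13]{IK} bounds the sum of
$|\sum_{u\le N}a_u\chi(u)|^2$ over primitive $\chi$ of modulus below $2R$ by
$O((R^2+N)\|a\|^2)$. By Cauchy--Schwarz, the range $R\le r_1<2R$ therefore
contributes at most $x^{o(1)}N(R^2+N)/(Rr_2^2r_3^{3/2})$. Here $R\le Q$ and
$2Rr_2r_3>Z$, so the total is at most $x^{o(1)}(NQ+N^2Z^{-1/2})$.
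\end{proof}

The second estimate lets us enlarge the modulus by a little more than
$x^{1/8}$. Take a $C^\infty$ function $0\le W_0\le1$ which equals $1$ on
$[x^{1/2},x^{1/2}F^{13}]$, is supported in $[x^{1/2}/2,2x^{1/2}F^{13}]$, and
satisfies $W_0^{(j)}\ll_jx^{-j/2}$.

\begin{proposition}\label{prop:box}
There are absolute constants $\delta_0>0$ and $C_0\ge6$ with the following
property. Fix $0<\delta\le\delta_0$, and let $\varepsilon$ be small in terms
of $\delta$. Let $\Psi(w):=\sum_{d\mid w}\xi_d$, where the $\xi_d\ll x^{o(1)}$
are real and supported on squarefree, $F$-smooth $d\in[D,Dx^{2\delta}]$
coprime to $M$, with $1\le D\le x^{1/8}$. Suppose that $\Psi$ is a linear
combination of the $\ram_r$ with $r>Z$. Then
\[
\sum_{Q/F<q\le Q}\bigg|\sum_{uv+qw=M}\alpha_u\beta_vW_0(w)\Psi(w)\bigg|
\le x^{1+o(1)}/F.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Removing $\alpha$ and $\beta$.}
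Let $J:=\lfloor F^{12}\rfloor$. Let $\mathcal G$ be the set of integer
solutions of $uv+qw=M$ with $|u|,|v|\le N$ and $Q/F<q\le Q$. Replacing $u,v$
by $u+iq,v+jq$ turns $w$ into $w_{ij}:=w-iv-ju-ijq$. Write
$\Psi_{ij}:=W_0(w_{ij})\Psi(w_{ij})\ll x^{o(1)}$ for $1\le i,j\le J$. The
fourth power of the norm of the matrix $(\Psi_{ij})$ is at most
\[ \mathcal B:=\sum_{i,i',j,j'}\Psi_{ij}\Psi_{ij'}\Psi_{i'j}\Psi_{i'j'}\ge0. \]
Averaging over the shifts, we bound our sum by
\[
\frac1{J^2}\sum_{\mathcal G}\Big|\sum_{i,j}\alpha_{u+iq}\beta_{v+jq}\Psi_{ij}\Big|
\le\frac1J\sum_{\mathcal G}\mathcal B^{1/4}
\le\frac{|\mathcal G|^{3/4}}J\Big(\sum_{uv+qw=M}U(u,v,q)\,\mathcal B\Big)^{1/4}.
\]
Here $U$ is a $C^\infty$ majorant for the ranges of $u,v,q$, supported where
$|u|,|v|\le2N$ and $Q/2F\le q\le2Q$. By the divisor bound, its support holds
at most $N^2x^{o(1)}$ solutions. So the terms with $i=i'$ or $j=j'$ contribute
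at most $J^3N^2x^{o(1)}$ to the last sum. As $N^2J^{-1/4}\ll x/F$, it suffices
to show that each other quadruple $(i,i',j,j')$ contributes $O(x/F^{10})$.

Fix such a quadruple, and change variables by
\[
\begin{pmatrix}w_1&w_2\\w_3&w_4\end{pmatrix}:=
\begin{pmatrix}w_{ij}&w_{ij'}\\w_{i'j}&w_{i'j'}\end{pmatrix}=
\begin{pmatrix}1&i\\1&i'\end{pmatrix}
\begin{pmatrix}w&-u\\-v&-q\end{pmatrix}
\begin{pmatrix}1&1\\j&j'\end{pmatrix}.
\]
With $\Delta:=|(i-i')(j-j')|\le F^{24}$, the equation becomes
$w_1w_4-w_2w_3=h$, where $h=\pm\Delta M$. The image of $\Z^4$ is a union of
classes modulo $\Delta$. We shall show that, for $\mathbf w$ in each class,
\begin{equation}\label{eq:four}
\sum_{w_1w_4-w_2w_3=h}W(\mathbf w)\prod_{\nu=1}^4\Psi(w_\nu)
\ll F^{O(1)}x\,(Z^{-1/2}+x^{-\delta}),
\end{equation}
where $W:=U\prod_\nu W_0(w_\nu)$. The exponents $O(1)$ in this proof do not
depend on $C_0$. So \eqref{eq:four} suffices, on taking $C_0$ large and then
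$\varepsilon$ small.

We use the variables $w_1$, $w_2$ and $z:=w_1w_4\in(0,4xF^{26}]$. As a
function of $(w_1/\sqrt x,w_2/\sqrt x,z/x)$, the weight $W$ has derivatives
of order $j$ that are $\ll_jF^{O(j)}$. For fixed $w_1,w_2$, let $f(z)$ equal
$\Psi(w_3)\Psi(w_4)$ if $w_3=(z-h)/w_2$ and $w_4=z/w_1$ are integers in the
prescribed classes, and $0$ otherwise. This function is periodic. By the
\textsf{main term} we mean the result of replacing $\sum_zWf$ by the mean of
$f$ times $\int W\,dz$.

\step{Step 2: The main term.}
The permitted $z$, if any, form a progression $z_0+\Delta[w_1,w_2]t$, along
which $w_3,w_4$ are linear in $t$. By \eqref{eq:ram} and our hypothesis,
$\Psi=\sum_{r>Z}\lambda_r\ram_r/r$, where
$\lambda_r=r\sum_{r\mid d}\xi_d/d\ll x^{o(1)}$ is supported on squarefree $r$
coprime to $M$.

Let $p\nmid h$. Then $p$ never divides both $w_3$ and $w_4$. It divides each
of them for at most one $t\bmod p$, and for exactly one if $p\nmid w_1w_2$.
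So the means of $\ram_p(w_3)$, $\ram_p(w_4)$ and $\ram_p(w_3)\ram_p(w_4)$ lie
in $[-1,1]$, and the first two vanish if $p\nmid w_1w_2$. For $p\mid\Delta$
we use $|\ram_p|\le p$. Inserting the factor $(r/Z)^{1/2}>1$ in the expansion
of $\Psi(w_3)$, we obtain
\[
|\E_t\Psi(w_3)\Psi(w_4)|\le\frac{x^{o(1)}}{Z^{1/2}}
\prod_{p\mid\Delta}4\sqrt p\prod_{p\mid w_1w_2}4\prod_p(1+p^{-3/2})
\ll\frac{F^{O(1)}}{Z^{1/2}}.
\]
Since $\sum_{w_1,w_2\le x}1/[w_1,w_2]\ll(\log x)^3$, the main term satisfies
\eqref{eq:four}.

\step{Step 3: The remainder.}
On a class modulo $\Delta$ we can write
$\Psi(w)=\sum_{d\mid w}\xi_d'$, with $\xi_d'\ll x^{o(1)}$ supported on
squarefree, $F$-smooth $d\in[D/\Delta,Dx^{2\delta}]$ coprime to $h$. Expand
all four factors in this way and fix the divisors $d_\nu\mid w_\nu$. We may
assume $(d_1d_4,d_2d_3)=1$, as otherwise no $z$ qualifies. For $\nu=1,2$
write $w_\nu=d_\nu g_\nu s_\nu$, where $g_\nu$ is composed of primes dividing
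$\Delta$ and $(s_\nu,\Delta)=1$. Fix $g_1,g_2$, which can be done in
$x^{o(1)}$ ways, and fix $s_1,s_2$ modulo $\Delta$. We call the resulting
part of the remainder a \textsf{piece}.

In a piece, $z$ lies in prescribed classes modulo $\Delta g_1$ and
$\Delta g_2$, and satisfies $d_1d_4s_1\mid z$ and $d_2d_3s_2\mid z-h$. Put
$\Delta':=\Delta[g_1,g_2]$. Unless the piece is empty, we can write
$z=z_0+\Delta'd_1d_2d_3d_4t$, with $z_0$ a fixed least nonnegative residue.
The conditions that remain are $s_\nu\mid\Lambda_\nu(t)$, where
\[
\Lambda_1(t):=\frac z{d_1d_4},\quad\Lambda_2(t):=\frac{z-h}{d_2d_3},\qquad
b_1=\Delta'd_2d_3,\quad b_2=\Delta'd_1d_4.
\]
The values of $\Lambda_1$ are coprime to $d_2d_3$ and those of $\Lambda_2$ to
$d_1d_4$, so we may require $(s_\nu,b_\nu)=1$. The range of $t$ has length
\[ T:=4xF^{26}/(\Delta'd_1d_2d_3d_4). \]

By the divisor bound and $\varrho(s_1,s_2)\le1/[s_1,s_2]$, every piece is
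$\ll(T+1)x^{o(1)}$. Hence the pieces in which one of $g_1$, $g_2$,
$(d_1,d_4)$, $(d_2,d_3)$ exceeds $x^\delta$ contribute
$\ll F^{O(1)}x^{1-\delta}$ in all.

In the other pieces, $T\ge x^{1/2-10\delta}$ and $b_\nu\le x^{1/4+7\delta}$.
We take $b_1'':=\Delta'(d_2,d_3)^2$ and $b_2'':=\Delta'(d_1,d_4)^2$, which
are at most $x^{5\delta}$. Moreover $(b_1,b_2)=\Delta'$,
$b_2\Lambda_1-b_1\Lambda_2=\Delta'h\ne0$ and $m_\nu\ll b_\nu T$. Finally,
$s_1/\sqrt{b_1T}\le\sqrt{d_4/d_1}\le x^{2\delta}$, and likewise for $s_2$.
If $\delta_0$ is small, then $T^\kappa\ge x^{12\delta}$. After a smooth
dyadic partition of $s_1$ and $s_2$, Proposition~\ref{prop:divisor} bounds
the piece by $O(Tx^{-\delta})$. The sum of $T$ over all pieces is
$\ll F^{O(1)}x$, and \eqref{eq:four} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The plan is to fix $M$, to save $L^{1/8+\delta}$ from some small divisors of
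$n'$ by Proposition~\ref{prop:box}, to save $L^{1/2}$ from one large divisor
by Lemma~\ref{lem:BV}, and to save $L$ from $n$ itself.

Fix an integer $k$ with $\delta:=1/(8k)\le\delta_0$, put $Y:=x^\delta$, and
let $\varepsilon$ be small. Implied constants may now depend on $k$. We
discard the exceptions in Proposition~\ref{prop:structure}, applied with
$\varepsilon/2$. Then $M$ lies in
\[ \mathcal M:=\{M\in(x/F,X]:M/H(M)\le F^{1/2}\}, \]
and $|\mathcal M|\le F^{1/2}x^{o(1)}$ by Lemma~\ref{lem:H}(c).

Fix $M\in\mathcal M$. Let $\mathcal S$ be the set of squarefree, $F$-smooth
$d$ coprime to $M$ with $\sigma(d)\mid M$. This set contains $a'$ and is
closed under taking divisors. For $d\in\mathcal S$ we have
$\sigma(d)/H(\sigma(d))\le M/H(M)$, so $H(\sigma(d))\ge d/F$.
Lemma~\ref{lem:H}(a) then gives, for every $R>0$,
\begin{equation}\label{eq:tail}
\sum_{d\in\mathcal S,\ d>R}1/d\le(F/R)^\eta L^{o(1)}.
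\end{equation}
Put $\mathcal Q:=\mathcal S\cap(Q/F,Q]$. Let $\nu_j(w)$ count the tuples of
pairwise coprime divisors $d_1,\dots,d_j\in\mathcal S\cap(Y,YF]$ of $w$, with
$\nu_0:=1$.

Since $a$ and $a'$ are $F$-smooth and of size $x^{1+o(1)}$, we can write
$n=uv$ with $(u,v)=1$ and $u,v\le N$, and $n'=qw$ with $q\in\mathcal Q$,
$W_0(w)=1$ and $\nu_{k+1}(w)\ge1$. Fix $M_1:=\sigma(u)$ and $M_2:=\sigma(v)$,
so that $M_1M_2=M$. Let $\alpha,\beta$ be the indicator functions of
$\sigma^{-1}(M_1)\cap[1,N]$ and $\sigma^{-1}(M_2)\cap[1,N]$. The number of
pairs with these $M_1,M_2$ is at most $\Sigma_{k+1}$, where
\[ \Sigma_j:=\sum_{q\in\mathcal Q}\ \sum_{uv+qw=M}\alpha_u\beta_vW_0(w)\nu_j(w). \]

Let $1\le j\le k+1$. By \eqref{eq:ram},
\[ \nu_j(w)=\sum_{d_1,\dots,d_j}\one_{d_1\cdots d_{j-1}\mid w}\,
\frac1{d_j}\sum_{r\mid d_j}\ram_r(w), \]
the sum being over pairwise coprime elements of $\mathcal S\cap(Y,YF]$. Let
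$\Psi(w)$ be the part with $r>Z$. Again by \eqref{eq:ram}, $\Psi$ satisfies
the hypotheses of Proposition~\ref{prop:box} with $D=Y^{j-1}$. For
$1\le w\le X$ we have $\sum_{r\le Z}(r,w)/r\ll\tau(w)\log x=L^{o(1)}$. So by
\eqref{eq:tail} with $R=Y/Z$, the part with $r\le Z$ is at most
$L^{-\delta+O(\varepsilon)}\nu_{j-1}(w)$. Consequently,
\[ \Sigma_j\le L^{-\delta+O(\varepsilon)}\Sigma_{j-1}+x^{1+o(1)}/F. \]
Next, $\Sigma_0\le\sum_{u,v}\alpha_u\beta_v\#\{q\in\mathcal Q:q\mid M-uv\}$,
where $M-uv\ge1$. The inner count is $\sum_r\lambda_r\ram_r(M-uv)/r$ with
$\lambda_r:=\sum_{q\in\mathcal Q,\,r\mid q}r/q\ll\log x$.
Lemma~\ref{lem:BV} handles the terms with $r>Z$. For $r\le Z$,
\eqref{eq:tail} gives $\lambda_r\le L^{-1/2+O(\varepsilon)}$, and we argue as
before. As $(k+1)\delta=1/8+\delta$, we conclude that
\[
\Sigma_{k+1}\le L^{-5/8-\delta+O(\varepsilon)}\sum_{u,v}\alpha_u\beta_v
+x^{1+o(1)}/F.
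\]

Now sum over the at most $F^{1/2}x^{o(1)}$ choices of $M_1,M_2$. The error
terms save a power of $x$. Every $M\in\mathcal M$ has $H(M)\ge x/F^2$. So, by
Lemma~\ref{lem:H}(a), the number of $u,v$ with
$\sigma(u)\sigma(v)\in\mathcal M$ is at most
\[
\sum_{u,v\le X}\frac X{uv}\bigg(\frac{H(\sigma(u))H(\sigma(v))}{x/F^2}\bigg)^\eta
\le xL^{-1+O(\varepsilon)}.
\]
Thus $A(x)\le xL^{-13/8-\delta+O(\varepsilon)}+xL^{-2+o(1)}$. Taking
$\varepsilon$ small proves the theorem with $c=13/8+\delta/2$.
\end{proof}

\section{Proof of Proposition \ref{prop:divisor}}\label{sec:divisor}

In this section we keep only the notation of Proposition~\ref{prop:divisor}.
Again we start with two lemmas.

\begin{lemma}\label{lem:L4}
Let $b$ be squarefree and $(m,b)=1$. Define $\psi$ on $\PP^1(\Z/b)$ by
$\psi(u:c):=\e(mu\bar c/b)$ if $(c,b)=1$, and $\psi(u:c):=0$ otherwise. For
every function $f$ on $\PP^1(\Z/b)$,
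\[ \E_{\gamma\in\SL_2(\Z/b)}\Big|\sum_\xi f(\xi)\psi(\gamma\xi)\Big|^4
\le\tau(b)^{O(1)}\|f\|^4. \]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem and Minkowski's inequality, it suffices to
treat an odd prime $b=p$. The absolute value depends only on the bottom row
$(c,d)$ of $\gamma$, and we may drop the term $\xi=\infty$. If $c=0$, then
$\gamma\xi=\xi/d^2+\text{const}$, and by Parseval these rows contribute
$O(\|f\|^4)$. If $c\ne0$, then $\gamma\xi=\text{const}-1/(c^2(\xi+z))$ with
$z=d/c$. So we need
\[ \sum_{y\ne0}\sum_z\Big|\sum_{\xi\ne-z}f(\xi)\e(y\,\overline{\xi+z}/p)\Big|^4
\ll p^2\|f\|^4. \]
The square of the absolute value is
$O(\|f\|^2)+\sum_{\xi\ne\xi'}f(\xi)\overline{f(\xi')}\,\e(y\overline{g(z)}/p)$,
where $g(z):=(z+\xi)(z+\xi')/(\xi'-\xi)$ and terms with $g(z)=0$ are read as
$0$. These polynomials $g$ are distinct and have discriminant $1$. Let $E$ be
the matrix with entries $\e(y\overline{g(z)}/p)$, rows
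$(y,z)\in\mathbb F_p^\times\times\mathbb F_p$, and a column for every $g$ of
degree at most $2$ and discriminant $1$. It is enough to show that
$\|E\|\ll p$.

Write $E=GI$. Here $I$ has entries $\one_{g(z)=a}$, with rows
$(a,z)\in\mathbb F_p^\times\times\mathbb F_p$, and $G$ acts in the first
coordinate with kernel $\e(y\bar a/p)$. Then $\|G\|\le\sqrt p$, and $G$
multiplies constants by $-1$. Let
\[ N((a,z),(a',z')):=\#\{(s,t)\in\mathbb F_p^2:s-t=z'-z,\ st=aa'\}. \]
Completing the square shows that $II^*$ agrees with $N$ where $z\ne z'$.
Where $z=z'$, the entries of $II^*$ are $p\one_{a=a'}$ and those of $N$ are
at most $2$. Hence $\|II^*-N\|\le3p$. For a multiplicative character $\chi$,
the matrix $N$ sends $\chi(a)\e(nz/p)$ to $\bar\chi(a)\e(nz/p)$ times a
product of two Gauss sums. This product has modulus at most $p$ unless $\chi$
is trivial and $n=0$, when it is $(p-1)^2$. So $II^*$ is $(p-1)^2$ times the
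projection onto constants, plus a matrix of norm $O(p)$. It follows that
$\|EE^*\|\ll p^2$.
\end{proof}

The next lemma is an instance of the $q$-van der Corput method.

\begin{lemma}\label{lem:vdC}
Let $P$ be large and $Q\ge P^9$. For $1\le r\le8$, let $\epsilon_r=\pm1$, let
$s_r\in\Z$, and let $c_r\le2Q$ be a positive integer, coprime to $b$ and
exactly divisible by a prime $p_r\in(P,2P]$, with $p_r=p_1$ if $c_r=c_1$.
Suppose that $p_1$ divides neither $h$ nor any nonzero $c_r-c_1$ or
$s_r-s_1$, and that the $\epsilon_r$ with $(c_r,s_r)=(c_1,s_1)$ have nonzero
sum. If $|\Pi|\le1$ has period $q_0\le P$, and $I$ is an interval of length
at most $2Q$, then
\[ S:=\sum_{d\in I}\Pi(d)\prod_{r=1}^8
\e\big(\epsilon_rh\,\overline{b(d+s_r)}/c_r\big)\ll QP^{-1/1024}, \]
where undefined terms are read as $0$.
\end{lemma}

\begin{proof}
Write $c_r=p_rq_r$, and split the $r$th factor into a factor of period $p_r$
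and one of period $q_r$. Let $g$ be the product of the former factors. Put
$H:=\lfloor P/2\rfloor$, so that $Hq_r\le Q$ for $0\le r\le8$. If
$|\varphi|\le1$ has period $q_r$ and $z$ is supported in $I$, then shifting
and Cauchy--Schwarz give
\[ \Big|\frac1Q\sum_d\varphi(d)z(d)\Big|^2\ll
\E_{|n|<H}\Big|\frac1Q\sum_dz(d+nq_r)\overline{z(d)}\Big|. \]
Nine applications remove $\Pi$ and the factors of periods $q_1,\dots,q_8$.
This yields
\[ |S/Q|^{512}\ll\E_{|n_0|,\dots,|n_8|<H}
\Big|\frac1Q\sum_{d\in I_{\mathbf n}}g_{\mathbf n}(d)\Big|. \]
Here $I_{\mathbf n}$ is a subinterval of $I$, and $g_{\mathbf n}(d)$ is the
product of the values $g(d+\sum_i\omega_in_iq_i)$ over $\omega\in\{0,1\}^9$,
half of them conjugated. Its period is at most $(2P)^8\ll Q/P$. So up to
$O(1/P)$ we may pass to its complete average, which is bounded by that of its
factor modulo $p_1$.

Only the $r$ with $c_r=c_1$ contribute to that factor, and $p_1$ divides none
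of the $q_i$. For all but a proportion $O(1/P)$ of the $\mathbf n$, no number
$s_r+\sum_i\omega_in_iq_i$ with $\omega\ne0$ is congruent to $s_1$ modulo
$p_1$. The phase is then a rational function of bounded degree with a simple
pole at $-s_1$. By Weil's bound \cite{Weil}, its complete average is
$O(P^{-1/2})$.
\end{proof}

We also need the noncommutative Khintchine inequality of Lust-Piquard
\cite{LP}, in the following form. If $A_s$ are complex matrices of the same
size, and $B=\sum_sz_sA_s$ with the $z_s$ independent and uniform on the unit
circle, then
\begin{equation}\label{eq:khintchine}
\E\tr(BB^*)^4\ll\tr\Big(\sum_sA_sA_s^*\Big)^4+\tr\Big(\sum_sA_s^*A_s\Big)^4,
\end{equation}
with an absolute constant.

\begin{proof}[Proof of Proposition \ref{prop:divisor}]
Write $U\lesssim V$ for $U\ll K^{O(1)}V$, with an exponent independent of
$\kappa$. Thus logarithms and divisor functions are $\lesssim1$. We bound our
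sum by $\lesssim T^{1-c_0}$ with an absolute $c_0>0$, which suffices when
$\kappa$ is small. Put $h:=m_1b_2-m_2b_1$.

In outline, the Fourier transform of the $\nu$th divisor sum near a fraction
$\bar d/c$ is an explicit phase times a function of $(c,d)$ modulo $b_\nu$.
For $a\mid b_\nu'$, let $(c,d)$ run over the $a^2$ classes modulo $b_\nu$
that lie in one class modulo $b_\nu/a$. The values of this function then lie
in a fixed space of dimension only about $a$. On such configurations the
phase $\e(h\overline{b_1b_2d}/c)$ behaves randomly, so it cannot correlate
with a product of two such functions.

\step{Step 1: Reduction to an integral.}
Expanding $W$ in a Fourier series and truncating at $K^2$, we may assume that
$W=W_1(y_1)W_2(y_2)V(y_3)$. The factors have supports in $[1/2,3]$, $[1/2,3]$
and $[-2,2]$, and $j$th derivatives $O_j(K^{2j})$. Detect
$s_\nu\mid\Lambda_\nu(t)$ by \eqref{eq:ram}, and write $s_\nu=r_\nu c_\nu$,
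where $c_\nu$ is the modulus of the Ramanujan sum. As
$\sum1/(r_1r_2)\lesssim1$, we may fix $r_1,r_2$. After changing the classes
that define $\mathcal S_\nu$ and conjugating $W_2$, we must compare
\[
\mathcal I:=\sum_tV(t/T)f_1(t)\overline{f_2(t)},\qquad
f_\nu(t):=\sum_{c\in\mathcal S_\nu}\frac{W_\nu(c/C_\nu)}c\,\ram_c(\Lambda_\nu(t)),
\]
with $T\int V$ times the mean of $f_1\overline{f_2}$. Here
$C_\nu:=S_\nu/r_\nu$.

If $C_1C_2\le T/K^3$, then every nonzero frequency of $f_1\overline{f_2}$ is
at distance $\gg K^3/T$ from $\Z$, and the difference is negligible by
Poisson summation. So let $C_1C_2>T/K^3$. The mean vanishes unless
$C_1\asymp C_2$, and it is then
$\ll\sum_{c\asymp C_1}|\ram_c(h)|/c^2\lesssim T^{-1/2}$. It remains to bound
$\mathcal I$. Put $\rho_\nu:=C_\nu/\sqrt T\lesssim\sqrt{b_\nu}$. By symmetry
assume $\rho_1\le\rho_2$, so that $\rho_2\gtrsim1$.

Let $V_1:=V$, and let $V_2$ be a fixed cutoff equal to $1$ on $[-2,2]$. Then
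$\mathcal I=\int_0^1\Phi_1\overline{\Phi_2}$, where
$\Phi_\nu(\theta):=\sum_tV_\nu(t/T)f_\nu(t)\e(-t\theta)$. We often suppress
the index $\nu$. By Poisson summation,
\[ \Phi(\theta)=\sum_{c\in\mathcal S}\ \sum_{u\in\Z,\,(u,c)=1}
\frac Tc\,W(c/C)\,\e(um\bar b/c)\,\widehat V(T(\theta-u/c)). \]
With negligible error we truncate $\widehat V$ smoothly at $K^3$. Using
$\bar b/c\equiv-\bar c/b+1/(bc)\pmod1$ and $|m|\le KbT$, we obtain
\begin{equation}\label{eq:lattice}
\Phi(\theta)=\frac{\sqrt T}\rho\,\e\Big(\frac{m\theta}b\Big)\sum_{(u,c)=1}
\Omega\Big(\frac{\mathbf z_\theta(u,c)}\rho\Big)\chi(u,c),\qquad
\mathbf z_\theta(u,c):=\Big(\frac c{\sqrt T},\sqrt T(u-c\theta)\Big).
\end{equation}
Here $\Omega$ is supported in a ball of radius $\lesssim1$, and its
derivatives up to order $5$ are $\lesssim1$. Also
$\chi(u,c):=\e(-mu\bar c/b)$ for $c\in\mathcal S$, and $\chi(u,c):=0$
otherwise.

\step{Step 2: Changing basis.}
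For $\gamma=\left(\begin{smallmatrix}u&u'\\c&d\end{smallmatrix}\right)
\in\SL_2(\Z/b)$ put
\[ F_\alpha(\gamma):=\sum_{\mathbf n\in\Z^2}\alpha(\mathbf n)\chi(\gamma\mathbf n). \]
Left multiplication of $\gamma$ by
$\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ multiplies this
by $\e(-my/b)$, so $|F_\alpha|$ depends only on $(c,d)\bmod b$. Call $\alpha$
\textsf{admissible} if it is supported on primitive vectors, with $\lesssim1$
of them above each point of $\PP^1(\Z/b')$. Splitting $\mathbf n$ into
classes modulo $b''$ and applying Lemma~\ref{lem:L4} modulo $b'$, we get
\begin{equation}\label{eq:L4}
\E_\gamma|F_\alpha(\gamma)|^4\lesssim\|\alpha\|^4\qquad
\text{for admissible }\alpha.
\end{equation}

Let $|\cdot|$ be the supremum norm, and fix $R_1,R_2$ with $R_1R_2\lesssim1$.
Suppose that $\mathbf z_\theta$ takes the columns of $\gamma\in\SL_2(\Z)$ to
vectors $\mathbf e_1,\mathbf e_2$ with $|\mathbf e_i|\le R_i$. Write the
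summation vector in \eqref{eq:lattice} as $\gamma\mathbf n$. Since
$\mathbf z_\theta$ preserves area, only $|n_1|\lesssim\rho R_2$ and
$|n_2|\lesssim\rho R_1$ occur. A centered box of area $\mathcal A$ contains
$O(1+\mathcal A/D)$ primitive vectors of any lattice of covolume $D$. So our
box contains $\lesssim1+\rho^2$ primitive vectors, and, as
$\rho^2\lesssim b'$, any function on them is admissible.

For each such $\mathbf n$, the function
$(\mathbf y_1,\mathbf y_2)\mapsto
\Omega((n_1R_1\mathbf y_1+n_2R_2\mathbf y_2)/\rho)$ has derivatives
$\lesssim1$ up to order $5$. Multiply it by a cutoff equal to $1$ on
$[-1,1]^4$ and expand it in a Fourier series of period $4$. This gives
admissible $\alpha_{\mathbf r}$, independent of $\theta$ and $\gamma$, with
\begin{equation}\label{eq:separate}
\Phi(\theta)=\frac{\sqrt T}\rho\,\e\Big(\frac{m\theta}b\Big)
\sum_{\mathbf r\in\Z^4}\e\Big(\frac{\mathbf r}4\cdot
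\Big(\frac{\mathbf e_1}{R_1},\frac{\mathbf e_2}{R_2}\Big)\Big)
F_{\alpha_{\mathbf r}}(\gamma),\qquad
\sum_{\mathbf r}\|\alpha_{\mathbf r}\|\lesssim1+\rho.
\end{equation}

\step{Step 3: A fourth moment.}
We claim that
\begin{equation}\label{eq:PhiL4}
\|\Phi\|_{L^4[0,1]}\lesssim\sqrt T\,(1+1/\rho).
\end{equation}
For each $\theta$, choose $\gamma$ so that $\mathbf e_1$ is a shortest
nonzero vector of $\mathbf z_\theta(\Z^2)$. Then $1/2R<|\mathbf e_1|\le1/R$
for a power of two $1\le R\le\sqrt T$. We can arrange that $\mathbf e_2$ is
at most $1/R$ in the coordinate where $\mathbf e_1$ is largest, and then
$|\mathbf e_2|\le4R$. Thus \eqref{eq:separate} applies with $R_1=1/R$ and
$R_2=4R$. In view of \eqref{eq:L4}, it is enough to show that each $R$ and
each class of $(c,d)\bmod b$ arise from a set of $\theta$ of measure
$\lesssim b^{-2}$.

Changing the top row of $\gamma$ only shifts $\theta$ by an integer. If the
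first coordinate of $\mathbf e_1$ is largest, then $|c|\asymp\sqrt T/R$ and
$|d|\le\sqrt T/R$. Since $b\lesssim\sqrt T$, the class contains
$\lesssim T/b^2$ such rows, and each confines $\theta$ to an interval of
length $O(1/T)$. Otherwise $|c|\le\sqrt T/R$ and $|d|\le4R\sqrt T$, which
allows $\lesssim RT/b^2$ rows. In this case $|u-c\theta|$ and $|u'-d\theta|$
are at most $1/(R\sqrt T)$. As $\det\gamma=1$, this forces
$\max\{|c|,|d|\}\ge R\sqrt T/2$, so the interval has length $O(1/(R^2T))$.
This proves \eqref{eq:PhiL4}.

If $\rho_1\le1$, then $|\Phi_1|\lesssim\sqrt T/\rho_1$ by \eqref{eq:lattice},
and $\Phi_1$ is supported on a subset of $[0,1]$ of measure
$\lesssim\rho_1^2$. Hence
\begin{equation}\label{eq:small}
|\mathcal I|\le\|\Phi_1\|_{L^{4/3}}\|\Phi_2\|_{L^4}\lesssim T\rho_1^{1/2}
\qquad(\rho_1\le1).
\end{equation}

\step{Step 4: Choice of shifts and moduli.}
Put $J:=\lfloor T^{10^{-6}}\rfloor$ and $P:=T^{1/20}$; we may assume
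$K\le J$. Let $a_\nu$ be the largest divisor of $b_\nu'$ not exceeding $J$,
and put $\ell_\nu:=b_\nu/a_\nu$. Either $a_\nu=b_\nu'$ or $a_\nu>J/K$. If
$\ell_2<KJ$, multiply $\ell_2$ by a prime in $(J,2J]$ not dividing $b_1b_2$.
In all cases
\[ (\ell_\nu,a_\nu)=1,\qquad\ell_\nu\lesssim\sqrt T/J,\qquad
\ell_2/(\ell_1,\ell_2)\ge J. \]
So the shifts $\mathbf s=\ell_1\mathbf j+\ell_2\mathbf k$, for
$\mathbf j,\mathbf k\in\{1,\dots,J\}^2$, are distinct and $\lesssim\sqrt T$.

Let $1\le Y\le J$ be a parameter, and put $Q:=Y\sqrt T$. From the primes in
$(P,2P]$, remove the $O(J^2)$ that divide $b_1b_2h$ or a nonzero number
$\ell_1j+\ell_2k$ with $|j|,|k|<J$. Let $\mathcal C$ be the set of
$c\in(Q,2Q]$ that are coprime to $b_1b_2$ and exactly divisible by a
remaining prime. Then
$\mathcal L:=\sum_{c\in\mathcal C}\phi(c)\gg Q^2/(\log T)^3$. Following
Jutila, define on $\mathbb R/\Z$
\[ \Theta:=\frac T{2\mathcal L}\sum_{c\in\mathcal C}\
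\sum_{u\bmod c,\,(u,c)=1}\one_{[u/c-1/T,\,u/c+1/T]}. \]
It has mean $1$, and by \eqref{eq:ram} its Fourier coefficient at $n\ne0$ is
$\ll\tau(|n|)Q\mathcal L^{-1}\min\{1,T/|n|\}$. So
$\|1-\Theta\|_{L^2}\lesssim1/Y$, and \eqref{eq:PhiL4} gives
\begin{equation}\label{eq:jutila}
\mathcal I-\int_0^1\Theta\,\Phi_1\overline{\Phi_2}\lesssim(1+1/\rho_1)\,T/Y.
\end{equation}

From here to the end of Step 5, the symbol $\lesssim$ also hides a bounded
power of $Y$. Fix $|\beta|\le1/T$. At $\theta=u/c+\beta$, take $\gamma$ with
first column $(u,c)$ and $1\le d\le c$. Then
\[ \mathbf e_1=\big(c/\sqrt T,-\sqrt Tc\beta\big),\qquad
\mathbf e_2=\big(d/\sqrt T,-\sqrt T(1/c+d\beta)\big), \]
and \eqref{eq:separate} applies with $R_1=R_2=3Y$. For $v=(c,d)$ let
$\gamma_v:=\left(\begin{smallmatrix}0&-\bar c\\c&d\end{smallmatrix}\right)$,
to any modulus coprime to $c$. Functions of $\gamma_v$ are read as $0$ when
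$c$ is not invertible. Modulo $b$ we have
$\gamma=\left(\begin{smallmatrix}1&u\bar c\\0&1\end{smallmatrix}\right)\gamma_v$,
whence
\[ \e(mu/(bc))F_\alpha(\gamma)=\e(m\overline{bd}/c)F_\alpha(\gamma_v). \]
Thus we are led to sums
\[ \Sigma:=\sum_{v\in\Z^2}\zeta(v)F_{\alpha_1}(\gamma_v)
\overline{F_{\alpha_2}(\gamma_v)},\qquad
\zeta(c,d):=\omega(c)\e(\lambda d)\e(h\overline{b_1b_2d}/c). \]
Here $F_{\alpha_\nu}$ belongs to the form $\Lambda_\nu$, the $\alpha_\nu$ are
admissible, $|\omega|=1$ and $\lambda$ is real. We set $\zeta(c,d):=0$ unless
$c\in\mathcal C$, $1\le d\le c$ and $(c,d)=1$. We shall prove that
\begin{equation}\label{eq:core}
\Sigma\lesssim TJ^{-1/8}\|\alpha_1\|\|\alpha_2\|.
\end{equation}

\step{Step 5: Local matrices.}
Factor $\chi=\chi'\chi''$, where $\chi'$ is a function on $\PP^1(\Z/a)$ as in
Lemma~\ref{lem:L4} and $\chi''$ has period $b/a$. Define vectors
$\mathbf w(v),\mathbf g(v)$ indexed by $\xi\in\PP^1(\Z/a)$ by
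\[ w_\xi(v):=\chi'(\gamma_v\xi),\qquad
g_\xi(v):=\sum_{\mathbf n\text{ above }\xi}\alpha(\mathbf n)\chi''(\gamma_v\mathbf n). \]
Then $F_\alpha(\gamma_v)=\mathbf g(v)^{\mathsf T}\mathbf w(v)$, the vector
$\mathbf w$ has period $a$, and $\mathbf g$ has period $\ell$. Moreover,
\begin{equation}\label{eq:frames}
\|\mathbf w(v)\|^2\lesssim J,\qquad
\big\|\E_{v\bmod a}\mathbf w(v)\mathbf w(v)^*\big\|\lesssim1,\qquad
\E_{v\bmod\ell}\|\mathbf g(v)\|^4\lesssim\|\alpha\|^4.
\end{equation}
The first bound holds because $\PP^1(\Z/a)$ has $\lesssim J$ points. The
second follows from Lemma~\ref{lem:L4} and Cauchy--Schwarz. For the third,
apply \eqref{eq:L4} with modulus $b/a$ to each $g_\xi$ and use Minkowski's
inequality.

Let $A(v)$ be the block matrix whose $(\mathbf k,\mathbf j)$ block is
\[ \zeta(v+\mathbf s)\,\mathbf w_1(v+\mathbf s)\,\mathbf w_2(v+\mathbf s)^*,
\qquad\mathbf s=\ell_1\mathbf j+\ell_2\mathbf k. \]
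It has $\lesssim J^3$ rows and columns, and it vanishes for $v$ outside a
square $\mathcal V$ of side $\lesssim\sqrt T$. Put
$\mathbf x_1(v):=(\mathbf g_1(v+\ell_2\mathbf k))_{\mathbf k}$ and
$\mathbf x_2(v):=(\mathbf g_2(v+\ell_1\mathbf j))_{\mathbf j}$. Averaging over
the shifts and using the periodicity of $\mathbf g_1,\mathbf g_2$, we get
\begin{equation}\label{eq:local}
\Sigma=J^{-4}\sum_{v\in\mathcal V}\mathbf x_1(v)^{\mathsf T}A(v)
\overline{\mathbf x_2(v)},\qquad
\sum_{v\in\mathcal V}\|\mathbf x_\nu(v)\|^4\lesssim TJ^4\|\alpha_\nu\|^4,
\end{equation}
the last bound coming from \eqref{eq:frames}.

We estimate $\|A(v)\|^8\le\tr(A(v)A(v)^*)^4$ by expanding in blocks. There
are $J^{16}$ terms. Each is a product of four values $\zeta(v+\mathbf s)$,
four values $\overline{\zeta(v+\mathbf s')}$, and a function of $v$ of period
$a_1a_2\le J^2$ and size $\lesssim J^8$. Call a term \textsf{balanced} if the
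multisets of the $\mathbf s$ and the $\mathbf s'$ agree.

In an unbalanced term, fix the first coordinate of $v$ and sum over the
second. The linear phases multiply to a constant. Some shift occurs with
nonzero net sign, and by the choice of $\mathcal C$, Lemma~\ref{lem:vdC}
applies with that shift listed first. Summed over $v$, all the unbalanced
terms therefore contribute $\lesssim J^{24}TP^{-1/1024}\le TJ^{15}$.

The balanced terms add up to $\E\tr(BB^*)^4$, where $B$ arises from $A(v)$ by
multiplying the blocks by independent uniform phases. We apply
\eqref{eq:khintchine}, with each $A_{\mathbf s}$ consisting of a single block
of $A(v)$. The matrix $\sum A_{\mathbf s}A_{\mathbf s}^*$ is block diagonal,
with $\mathbf k$th block
\[ \sum_{\mathbf j}|\zeta(v+\mathbf s)|^2\,\|\mathbf w_2(v+\mathbf s)\|^2\,
\mathbf w_1(v+\mathbf s)\mathbf w_1(v+\mathbf s)^*. \]
As $\mathbf j$ varies, $v+\mathbf s$ meets each class modulo $a_1$ at most
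$(2J/a_1)^2$ times. So by \eqref{eq:frames} this block has norm
$\lesssim J^3$. The same holds for $\sum A_{\mathbf s}^*A_{\mathbf s}$. Hence
the balanced terms contribute $\lesssim J^3\cdot J^{12}$ for each $v$.

Altogether $\sum_v\|A(v)\|^8\lesssim TJ^{15}$. H\"older's inequality in
\eqref{eq:local} now gives
$\Sigma\lesssim J^{-4}\cdot TJ^{15/8}\cdot J^2\|\alpha_1\|\|\alpha_2\|$,
which is \eqref{eq:core}.

\step{Step 6: Conclusion.}
By \eqref{eq:separate}, \eqref{eq:jutila} and \eqref{eq:core}, with the
original meaning of $\lesssim$,
\[ \mathcal I\lesssim(1+1/\rho_1)\,T\,(Y^{-1}+Y^{O(1)}J^{-1/8}). \]
Taking $Y$ to be a small power of $J$, we get
$\mathcal I\lesssim(1+1/\rho_1)T^{1-3c_0}$ with an absolute
$c_0\in(0,1/2)$. We use this when $\rho_1\ge T^{-2c_0}$, and \eqref{eq:small}
otherwise. In both cases $\mathcal I\lesssim T^{1-c_0}$.
\end{proof}

\end{document}
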